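\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{claim*}{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\ex}{ex}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Counting $F$-free hypergraphs beyond the container barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
There are at least $2^{\ex(n,F)}$ $k$-uniform hypergraphs on $n$ vertices with no copy of $F$, and both the regularity method and the container method show that this bound is correct up to a factor of $2^{o(n^k)}$. Much sharper estimates have so far depended on knowing the extremal hypergraphs, which are unknown for every complete $F$ with $k \ge 3$.

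In this paper, we show that no such knowledge is needed. If $F$ is any complete $k$-uniform hypergraph, then the number of $F$-free hypergraphs is $2^{\ex(n,F) + O(E)}$, where $E = n^{k-1}(\log n)^{O(1)}$. Moreover, almost every one of them lies, apart from $E$ edges, in an $F$-free hypergraph with at least $\ex(n,F) - E$ edges. This error term is smaller, by a power of $n$, than the size of the fingerprints in the container method. For an arbitrary $F$, we bound the error in terms of the rate at which the Tur\'an numbers approach the Tur\'an density, and thereby extend the power saving of Balogh, Bollob\'as, and Simonovits from graphs to all hypergraphs. We obtain corresponding error terms for hypergraphs with a prescribed number of edges and for Tur\'an's problem in random hypergraphs, at all densities above the threshold. All of these results follow from a single entropy inequality.
\end{abstract}

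\maketitle

\section{Introduction}

Let $F$ be a $k$-uniform hypergraph (a \emph{$k$-graph}), and let $\ex(n,F)$ be the largest number of edges in an $F$-free $k$-graph on $[n] = \{1,\ldots,n\}$. It is a guiding principle of extremal combinatorics that this one number governs the whole family of $F$-free $k$-graphs: it should tell us how many there are, what a typical one looks like, and how large a one can be found inside a random hypergraph. To first order, the principle is now a theorem. The transference results of Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch} and the container theorems of Balogh, Morris, and Samotij~\cite{BMS} and Saxton and Thomason~\cite{SaTh} establish it in great generality, see the survey~\cite{Co}. They do so even when nothing is known about $\ex(n,F)$.

Beyond the first order, the picture is quite different. For graphs there are very precise results, going back to Erd\H{o}s, Kleitman, and Rothschild~\cite{EKR}, but their proofs rest on a description of the extremal graphs. For hypergraphs such a description is rarely available. Even for the tetrahedron $K_4^{(3)}$, the asymptotics of $\ex(n,F)$ are the subject of Tur\'an's conjecture from 1941, and if the conjecture is true, then there are exponentially many extremal examples~\cite{Ko}. The general methods, on the other hand, have a limited precision. Recall that the \emph{$k$-density} of $F$ is
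\[
m_k(F) = \max\left\{ \frac{e(F')-1}{v(F')-k} \colon F' \subseteq F, \ v(F') > k \right\}.
\]
Containers for $F$-free $k$-graphs are indexed by fingerprints with about $n^{k-1/m_k(F)}$ edges, and a union bound over them contributes at least this much to the exponent of any resulting estimate. For the tetrahedron this is $n^{8/3}$, and for large cliques the exponent of $n$ approaches $k$.

In this work, we give a method that needs no structural information and is not subject to this barrier. Our main result, Theorem~\ref{thm:main}, is an entropy inequality for random $F$-free $k$-graphs. In the dense setting, it leads to error terms in which the $k$-density affects only the power of a logarithm. We describe its consequences in the rest of this section.

Throughout, $k \ge 2$ and $F$ is a fixed $k$-graph with at least two edges and no isolated vertices. We write $\kappa = m_k(F)$. Logarithms are natural unless a base is shown, and implied constants depend only on $F$. For real $x \ge k$, let
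\[
d(x) = \ex(\lfloor x \rfloor, F) \Big/ \binom{\lfloor x \rfloor}{k},
\]
and let $d(x) = 1$ for $0 \le x < k$. By averaging~\cite{KNS}, the function $d$ is non-increasing. Its limit is the \emph{Tur\'an density} $\pi = \pi(F) < 1$. Our error terms are expressed through the functions
\begin{equation}\label{eq:delta}
\delta(x) = \frac{1}{x} \int_0^x \big( d(y) - \pi \big) \, dy \qquad \text{and} \qquad \eta(x) = \delta(x) (\log x)^{\kappa+2}.
\end{equation}
One can bound $\delta$ without knowing $\pi$. Say that $F$ is \emph{covering} if every two of its vertices lie in a common edge. Examples include all complete $k$-graphs, the tetrahedron minus an edge, and the Fano plane. Standard arguments, recalled in Proposition~\ref{prop:rate}, give
\begin{equation}\label{eq:rates}
\delta(x) = O\left( \frac{\log x}{x} \right) \text{ if $F$ is covering,} \qquad \delta(x) = O(x^{-\gamma}) \text{ for every $F$,}
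\end{equation}
where $\gamma = \gamma(F) > 0$.

\subsection{The number of $F$-free hypergraphs}

Let $f_n(F)$ be the number of $F$-free $k$-graphs on $[n]$. Taking the subgraphs of an extremal example shows that $\log_2 f_n(F) \ge \ex(n,F)$. The matching upper bound
\begin{equation}\label{eq:EFR}
\log_2 f_n(F) \le \ex(n,F) + o(n^k)
\end{equation}
is due to Erd\H{o}s, Frankl, and R\"odl~\cite{EFR} for $k = 2$, to Nagle and R\"odl~\cite{NR} for $k = 3$, and to Nagle, R\"odl, and Schacht~\cite{NRS} in general. For complete graphs, the true error term has order $n$, by~\cite{EKR} and the work of Kolaitis, Pr\"omel, and Rothschild~\cite{KPR}. For arbitrary graphs, Balogh, Bollob\'as, and Simonovits~\cite{BBS04} reduced it to $O(n^{2-\gamma})$. Precise results are also known for a few $3$-graphs whose Tur\'an problem has been solved~\cite{BM11,BM12,PS}. To our knowledge, nothing beyond the reach of the container method was known for any complete $k$-graph with $k \ge 3$.

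\begin{thm}\label{thm:cliques}
If $F$ is a covering $k$-graph, and in particular if $F$ is complete, then
\[
\log_2 f_n(F) = \ex(n,F) + O\big( n^{k-1} (\log n)^{\kappa+3} \big).
\]
\end{thm}

For example, there are $2^{\ex(n,K_4^{(3)}) + O(n^2 \log^6 n)}$ tetrahedron-free $3$-graphs on $[n]$. Theorem~\ref{thm:cliques} is a special case of the following statement.

\begin{thm}\label{thm:count}
For every $k$-graph $F$,
\[
\log_2 f_n(F) = \ex(n,F) + O\big( \eta(n) \, n^k \big).
\]
In particular, the error term in~\eqref{eq:EFR} is $O(n^{k-\gamma})$ for some $\gamma = \gamma(F) > 0$.
\end{thm}

Thus, for every $\alpha \ge k-1$, we have $\log_2 f_n(F) \le \pi \binom{n}{k} + n^{\alpha + o(1)}$ if and only if $\ex(n,F) \le \pi \binom{n}{k} + n^{\alpha + o(1)}$. The theorem is of interest when $\pi > 0$. For the degenerate case $\pi = 0$, where different questions arise and sharper bounds are known, see~\cite{FMS,MS,Ya}.

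\begin{remark}\label{rem:families}
All of our theorems and their proofs apply without change to a finite forbidden family, once $e(F)$, $v(F)$, and $m_k(F)$ are replaced by their maxima over the family. In this generality, the error term $n^{k-1}(\log n)^{O(1)}$ is best possible. In Section~\ref{sec:count}, we exhibit, for each $k \ge 3$, a finite family with $\pi > 0$ and $\delta(x) = O(\log x / x)$ for which the error is $\Omega(n^{k-1} \log n)$. For complete $k$-graphs, the exponent $k-1$ is sharp when $k = 2$, but we do not know whether it is when $k \ge 3$. We do not claim that the powers of the logarithms are optimal.
\end{remark}

\subsection{Hypergraphs with a given number of edges}

Let $f_{n,m}(F)$ be the number of $F$-free $k$-graphs on $[n]$ with exactly $m$ edges. One of the principal applications of the container theorem~\cite[Theorem~8.1]{BMS} is the bound
\[
f_{n,m}(F) \le \binom{\ex(n,F) + \eps n^k}{m},
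\]
valid for each fixed $\eps > 0$ and all $m \ge C(\eps) n^{k-1/\kappa}$. Our next result makes the error term explicit. It says that the problem at density $p$ is controlled by Tur\'an's problem on about $np^\kappa$ vertices.

\begin{thm}\label{thm:sparse}
For every $k$-graph $F$, there is a constant $C$ with the following property. Let $1 \le m \le \binom{n}{k}$, let $p = m / \binom{n}{k}$, and let $s = np^\kappa$. If $s \ge 3$, then
\[
\binom{\ex(n,F)}{m} \le f_{n,m}(F) \le \binom{\ex(n,F) + \lceil C \eta(s) n^k \rceil}{m}.
\]
\end{thm}

Since $\eta(s) \to 0$ as $s \to \infty$, this contains the result of~\cite{BMS}. At the other end of the range, it shows that there are few extremal and nearly extremal hypergraphs, whatever they may be.

\begin{cor}\label{cor:extremal}
Let $F$ be a covering $k$-graph and let $t \ge 0$. The number of $F$-free $k$-graphs on $[n]$ with at least $\ex(n,F) - t$ edges is at most
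\[
\exp\Big( O\big( t \log n + n^{k-1} (\log n)^{\kappa+4} \big) \Big).
\]
\end{cor}

\subsection{The typical structure of $F$-free hypergraphs}

Almost all $K_{r+1}$-free graphs are $r$-partite~\cite{EKR,KPR}, and related descriptions are known for all forbidden non-bipartite graphs~\cite{BBS09}. For a hypergraph that satisfies a stability theorem, the container method gives a description up to $o(n^k)$ edges~\cite[Section~8]{BMS}. The following theorem requires no stability, and it has essentially the same error term as Theorem~\ref{thm:count}.

\begin{thm}\label{thm:structure}
Let $F$ be a $k$-graph and let $E = \eta(n) (\log n)^2 n^k$. For almost every $F$-free $k$-graph $G$ on $[n]$, there is an $F$-free $k$-graph $T$ on $[n]$ such that
\[
e(T) \ge \ex(n,F) - E \qquad \text{and} \qquad |G \setminus T| \le E.
\]
If $F$ is covering, then $E = O\big( n^{k-1} (\log n)^{\kappa+5} \big)$.
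\end{thm}

The hypergraphs $T$ play the role of containers for almost all $G$. Unlike the usual containers, they are themselves $F$-free. If $F$ is covering, then there are only $\exp( n^{k-1} (\log n)^{O(1)} )$ of them, by Corollary~\ref{cor:extremal}.

\subsection{Tur\'an's problem in random hypergraphs}

Write $G^{k}(n,p)$ for the binomial random $k$-graph and $\ex(X,F)$ for the size of a largest $F$-free subgraph of $X$. Conlon and Gowers~\cite{CG} (for strictly balanced $F$) and Schacht~\cite{Sch} proved that $\ex(G^k(n,p),F)$ is typically $(\pi + o(1)) p \binom{n}{k}$ when $s = np^\kappa \to \infty$. For balanced $F$, Lee, Lee, and Seo~\cite{LLS} recently showed that the corresponding thresholds are sharp. A union bound over fingerprints leaves a relative error of at least about $s^{-1/(2\kappa)}$. For covering $F$, we reduce this to $s^{-1/2 + o(1)}$.

\begin{thm}\label{thm:random}
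For every $k$-graph $F$, there is a constant $C$ with the following property. If $p \in (0,1]$ and $s = np^\kappa \ge 3$, then for every $\tau \ge 1$,
\[
\Ex\big[ \ex\big( G^k(n,p), F \big) \big] \le \left( \pi + C (\log s)^2 \Big( \delta(\tau) + \frac{\tau}{s} \Big) \right) p \binom{n}{k}.
\]
In particular, if $F$ is covering, then
\[
\Ex\big[ \ex\big( G^k(n,p), F \big) \big] = \left( \pi + O\left( \frac{(\log s)^3}{\sqrt{s}} \right) \right) p \binom{n}{k}.
\]
\end{thm}

Changing one edge alters $\ex(X,F)$ by at most one, so its variance is at most $p\binom{n}{k}$, and the same bounds hold with high probability as $s \to \infty$. The exponent $1/2$ cannot be improved for covering $F$ in general, since the largest cut in $G(n,1/2)$ typically has $n^2/8 + \Theta(n^{3/2})$ edges.

\subsection{Outline of the paper}

We state the entropy inequality in Section~\ref{sec:main}, where we also discuss its origins, and we prove it in Section~\ref{sec:proof}. Section~\ref{sec:count} contains the proofs of Theorems~\ref{thm:cliques}, \ref{thm:count}, and~\ref{thm:sparse} and of Corollary~\ref{cor:extremal}. Theorem~\ref{thm:structure} is proved in Section~\ref{sec:structure} and Theorem~\ref{thm:random} in Section~\ref{sec:random}.

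\section{The Main Theorem}\label{sec:main}

We write $H(\cdot)$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information, and we let $h(q) = -q \log q - (1-q) \log(1-q)$. We use their standard properties freely, see~\cite{CT}. Hypergraphs are identified with their edge sets. From now on, $r = e(F)$ and $c_F = r2^r$.

In one of our applications, the $k$-sets will carry more information than whether or not they are edges. We therefore work in the following setting.

\begin{defn}\label{defn:array}
An \emph{$F$-free array} on $[n]$ is a family $\xi = \big( \xi_e \colon e \in \binom{[n]}{k} \big)$ of random variables with values in a finite set $\Omega$, together with a set $\Omega_1 \subseteq \Omega$, such that
\begin{enumerate}[(a)]
\item the distribution of $\xi$ is invariant under permutations of $[n]$, and
\item the $k$-graph $G = \{ e \colon \xi_e \in \Omega_1 \}$ is always $F$-free.
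\end{enumerate}
\end{defn}

For $U \subseteq [n]$, let $\xi^U = ( \xi_e \colon e \cap U \ne \emptyset )$. Thus $\xi^U$ records the links of all vertices of $U$. Fix $e = \{n-k+1, \ldots, n\}$ and define, for $0 \le j \le n-k$,
\[
u_j = H\big( \xi_e \mid \xi^{[j]} \big) \qquad \text{and} \qquad q_j = \Pr\big( e \in G \mid \xi^{[j]} \big).
\]
The numbers $u_j$ are non-increasing, and each $q_j$ is a random variable. By symmetry, neither $u_j$ nor the distribution of $q_j$ changes if we replace $[j]$ and $e$ by any $j$-set and any $k$-set disjoint from it.

\begin{thm}\label{thm:main}
Let $\xi$ be an $F$-free array on $[n]$. For every real $K \ge 1$ and all integers $j \ge 0$ and $L \ge 1$ with $j + L \le n-k$,
\[
\Ex\big[ \min\{ 1, K q_j \} \big] \le d\big( L / K^\kappa \big) + c_F K \, ( u_j - u_{j+L} ).
\]
\end{thm}

The left-hand side is a soft version of the density of a container: it measures the proportion of $k$-sets that are still plausible edges after $j$ links have been seen. The theorem says that this proportion exceeds the extremal density only to the extent that the next $L$ links reduce the entropy of an edge.

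To see why this is useful, let $F$ be covering and let $G$ be a uniformly random $F$-free $k$-graph. If $K$ is logarithmic in $n$, then the left-hand side essentially bounds $u_j / \log 2$ from above. The excess $u_j / \log 2 - \pi$ is therefore at most about $1/L$ plus a multiple of its own decrement. This forces it to decay like $1/j$, up to logarithmic factors. By the chain rule, the total excess entropy of $G$ is then about $n^{k-1} \sum_j 1/j$. We record the iteration here, as it will be needed twice.

\begin{lemma}\label{lemma:iterate}
Let $B \ge 1$, $s \ge 3$, and $t = \lceil B \log s \rceil$, and let $g \colon [0,\infty) \to [0,\infty)$ be non-increasing. Suppose that $2 \ge x_0 \ge x_1 \ge \ldots \ge x_J$ and that
\[
x_j \le g(L) + B (x_j - x_{j+L})
\]
whenever $j \ge 0$, $L \ge 1$, and $j + L \le J$. Then $x_j \le g\big( j/(2t) \big) + 2/s$ for all $t \le j \le J$.
\end{lemma}

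\begin{proof}
Let $L = \lfloor j/t \rfloor \ge j/(2t)$ and $y_i = x_{iL} - g(L)$. The hypothesis gives $y_{i+1} \le (1 - 1/B) y_i$ for $0 \le i < t$. Hence $x_j - g(L) \le y_t \le 2e^{-t/B} \le 2/s$.
\end{proof}

Both ingredients of Theorem~\ref{thm:main} have precedents. That conditioning on a few variables makes the others nearly independent is the content of the pinning lemmas of Montanari~\cite{Mo} and of Raghavendra and Tan~\cite{RT}. Closest to our setting, entropy arguments of this kind were used by Kozma, Meyerovitch, Peled, and Samotij~\cite{KMPS} to estimate the volume of the metric polytope, and by Kozma and Samotij~\cite{KS} to study lower tails. The idea of producing well-distributed copies of $F$ from the Tur\'an numbers of small random vertex sets is taken from Ferber, McKinley, and Samotij~\cite{FMS}, and it goes back to the supersaturation argument of Erd\H{o}s and Simonovits~\cite{ES}.

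In the usual pinning arguments, one selects a good amount of conditioning by the pigeonhole principle and then pays for what has been revealed, much as one pays for a fingerprint. Here we use the inequality at every $j$, as a recursion, and the fact that it is \emph{linear} in $u_j - u_{j+L}$ is what yields the exponent $k-1$. The price is generality. Our argument relies on the symmetry between the vertices, and unlike the container theorem it does not apply to arbitrary systems of constraints, such as arithmetic progressions.

\section{Proof of the main theorem}\label{sec:proof}

Given a finite set $Y$ and a vector $q \in [0,1]^{\binom{Y}{k}}$, let $X_q$ be the random $k$-graph on $Y$ that contains each $e$ independently with probability $q_e$. Let
\[
\Phi(q) = - \log \Pr\big( \text{$X_q$ is $F$-free} \big) \in [0,\infty].
\]
We shall bound $\Phi$ from above and from below when $q$ is a vector of conditional edge probabilities.

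\subsection{Revealing links}

\begin{lemma}\label{lemma:pinning}
Let $\xi$ be an $F$-free array on $[n]$, and let $U, Y \subseteq [n]$ be disjoint sets with $|U| = j$ and $|Y| = L + k$. For $e \in \binom{Y}{k}$, let $q_e = \Pr( e \in G \mid \xi^U )$. Then
\[
\Ex\big[ \Phi(q) \big] \le \binom{L+k}{k} ( u_j - u_{j+L} ).
\]
\end{lemma}

\begin{proof}
Let $\xi[Y] = ( \xi_e \colon e \subseteq Y )$. Fix a value of $\xi^U$, let $P$ be the conditional law of $\xi[Y]$, and let $Q$ be the product of the marginals of $P$. The measure $P$ is supported on an event of $Q$-probability $e^{-\Phi(q)}$, so the relative entropy of $P$ with respect to $Q$ is at least $\Phi(q)$. Averaging over $\xi^U$, we obtain
\[
\Ex\big[ \Phi(q) \big] \le \sum_{e \in \binom{Y}{k}} H\big( \xi_e \mid \xi^U \big) - H\big( \xi[Y] \mid \xi^U \big).
\]
Each term of the sum equals $u_j$. Now expand the last entropy by the chain rule, in any order. Every $k$-subset of $Y$ other than $e$ meets $Y \setminus e$. Hence the term that corresponds to $e$ is at least $H( \xi_e \mid \xi^{U \cup (Y \setminus e)} ) = u_{j+L}$.
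\end{proof}

\subsection{Changing the scale}

For a set $J$ of edges, let $q^J = \prod_{e \in J} q_e$. We need a weighted form of Janson's inequality~\cite{Ja}, and we include the usual proof.

\begin{lemma}\label{lemma:Janson}
Let $\mathcal{A}$ be a non-empty family of non-empty subsets of $\binom{Y}{k}$, with $q^A > 0$ for all $A \in \mathcal{A}$. Give each $A \in \mathcal{A}$ a weight $\mu_A > 0$, and let
\[
\mu = \sum_{A} \mu_A \qquad \text{and} \qquad \Delta = \sum_{A \cap B \ne \emptyset} \frac{\mu_A \mu_B}{q^{A \cap B}},
\]
where the second sum is over ordered pairs, including those with $A = B$. Then $X_q$ contains no member of $\mathcal{A}$ with probability at most $\exp( -\mu^2 / \Delta )$.
\end{lemma}

\begin{proof}
Let $Z = \sum_B \mu_B \one[B \subseteq X_q] / q^B$, and let $Z_A$ be the part of this sum that comes from the sets $B$ meeting $A$. Put $\varphi(y) = \Ex[ e^{-yZ} ]$ for $y \ge 0$. Both $Z_A$ and $Z - Z_A$ are increasing functions of $X_q$, and the latter does not depend on the edges of $A$. By the inequalities of Harris~\cite{Ha} and Jensen,
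\begin{align*}
-\varphi'(y) = \sum_A \mu_A \Ex\big[ e^{-yZ} \mid A \subseteq X_q \big] & \ge \varphi(y) \sum_A \mu_A \Ex\big[ e^{-yZ_A} \mid A \subseteq X_q \big] \\
& \ge \varphi(y) \, \mu e^{-y\Delta/\mu},
\end{align*}
since $\sum_A \mu_A \Ex[ Z_A \mid A \subseteq X_q ] = \Delta$. Dividing by $\varphi(y)$ and integrating over $y \ge 0$ gives $-\log \Pr(Z = 0) \ge \mu^2 / \Delta$.
\end{proof}

The next lemma says that multiplying all edge probabilities by $K$ can be compensated by dividing the number of vertices by $K^\kappa$.

\begin{lemma}\label{lemma:scale}
If $|Y| \ge k$, $q \in [0,1]^{\binom{Y}{k}}$, and $K \ge 1$, then
\[
\sum_{e \in \binom{Y}{k}} \min\{ 1, K q_e \} \le d\big( |Y| / K^\kappa \big) \binom{|Y|}{k} + c_F K \, \Phi(q).
\]
\end{lemma}

\begin{proof}
Replacing each $q_e$ by $\min\{q_e, 1/K\}$ does not change the left-hand side and does not increase $\Phi(q)$, so we may assume that $Kq_e \le 1$ for all $e$. Let $\ell = \lfloor |Y| / K^\kappa \rfloor$. We may also assume that
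\[
D = \sum_e K q_e - d(\ell) \binom{|Y|}{k}
\]
is positive, and then $\ell \ge k$. Let $\rho = \binom{\ell}{k} / \binom{|Y|}{k}$.

Let $W$ be the subgraph of $X_{Kq}$ induced by an independent, uniformly random $\ell$-subset of $Y$. Let $\cP$ be a maximal family of edge-disjoint copies of $F$ in $W$, chosen by any fixed rule. Deleting the edges of these copies makes $W$ free of $F$, so $r|\cP| \ge e(W) - \ex(\ell,F)$. For a copy $A$ of $F$ on $Y$, let $\mu_A = \Pr(A \in \cP)$, and let $\mathcal{A}$ consist of the copies with $\mu_A > 0$. Then
\[
\mu = \Ex\big[ |\cP| \big] \ge \rho D / r.
\]

Let $J$ be a non-empty subset of some $A \in \mathcal{A}$, and suppose that $J$ spans $v(J)$ vertices. By the definition of $\kappa$, we have $|J| - 1 \le \kappa (v(J) - k)$. At most one member of $\cP$ contains $J$, and therefore
\[
\sum_{B \supseteq J} \mu_B \le \Pr( J \subseteq W ) \le K^{|J|} q^J \cdot \rho \left( \frac{\ell}{|Y|} \right)^{v(J) - k} \le K \rho \, q^J.
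\]
Summing over $A$ and over $J = A \cap B$, we find that $\Delta \le 2^r K \rho \mu$. By Lemma~\ref{lemma:Janson},
\[
\Phi(q) \ge \frac{\mu^2}{\Delta} \ge \frac{\mu}{2^r K \rho} \ge \frac{D}{c_F K}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a set $Y$ of $L + k$ vertices disjoint from $U = [j]$, and let $q$ be as in Lemma~\ref{lemma:pinning}. Each $q_e$ has the same distribution as $q_j$. Apply Lemma~\ref{lemma:scale} to $q$, take expectations, and divide by $\binom{L+k}{k}$. The theorem follows from Lemma~\ref{lemma:pinning}, since $d( |Y| / K^\kappa ) \le d( L / K^\kappa )$.
\end{proof}

\section{The number of $F$-free hypergraphs}\label{sec:count}

In this section, we deduce the counting results from Theorem~\ref{thm:main}. We start with the bounds~\eqref{eq:rates}, which follow from the next proposition by integration. Its proof consists of well-known arguments, see~\cite{ES}. We use the theorem of Erd\H{o}s~\cite{Er} that, for fixed $w$ and $v$, a $w$-graph on $n$ vertices that has no complete $w$-partite subgraph with all parts of size $v$ has $O( n^{w - v^{1-w}} )$ edges.

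\begin{prop}\label{prop:rate}
If $F$ is covering, then $d(n) \le \pi + \binom{k}{2} / n$ for all integers $n \ge k$. For every $F$, there is a $\gamma \in (0,1)$ such that $d(n) \le \pi + O(n^{-\gamma})$.
\end{prop}

\begin{proof}
If a $k$-graph on $t$ vertices has density $\rho$, then the densities of its balanced blow-ups tend to $\rho \, t(t-1) \cdots (t-k+1) / t^k \ge \rho - \binom{k}{2} / t$. Hence, if all of these blow-ups are $F$-free, then $\rho \le \pi + \binom{k}{2} / t$. A copy of a covering $F$ in a blow-up has no two vertices in the same class. In this case, therefore, all blow-ups of an $F$-free $k$-graph are $F$-free, and the first assertion follows.

For the second, let $G$ be an $F$-free $k$-graph on $n$ vertices with density $\pi + 2\eps$, where $\eps > 0$. Let $v = v(F)$ and $t = \lceil k^2 / \eps \rceil$. We may assume that $t \le n$, since otherwise $\eps = O(1/n)$. At least an $\eps$-proportion of the $t$-sets induce density at least $\pi + \eps$, and by the previous paragraph each of these sets contains a homomorphic image of $F$. There are $O(1)$ such images up to isomorphism. Hence one of them, say $F'$, with $w \le v$ vertices, has $\Omega( \eps (n/t)^w ) = \Omega( \eps^{v+1} n^w )$ labelled copies in $G$. For some partition of $V(G)$ into $w$ classes, a constant proportion of these copies have their $i$th vertex in the $i$th class for each $i$. Their vertex sets form a $w$-graph. It has no complete $w$-partite subgraph with parts of size $v$, because that would give a blow-up of $F'$ in $G$ containing $F$. Thus $\eps^{v+1} = O( n^{-v^{1-w}} )$.
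\end{proof}

We shall use the following consequences of~\eqref{eq:delta} without further mention. The function $\delta$ is non-increasing, and for $x > 0$ and $a \ge 1$,
\[
d(x) - \pi \le \delta(x), \qquad \delta(x/a) \le a \, \delta(x), \qquad \delta(a) \ge \frac{1-\pi}{a}.
\]
In particular, $1/s = O(\eta(s))$ for $s \ge 3$. Moreover, for every integer $J \ge 1$ and real $R \ge 1$,
\begin{equation}\label{eq:sum}
\sum_{j=0}^{J-1} \big( d(j/R) - \pi \big) \le 2 \int_0^J \big( d(y/R) - \pi \big) \, dy = 2J \, \delta(J/R),
\end{equation}
since $d$ is non-increasing and constant on $[0,1]$. Finally, by the concavity of the logarithm,
\begin{equation}\label{eq:Gibbs}
h(q) + q \log z \le \log(1+z) \qquad \text{for all $q \in [0,1]$ and $z > 0$.}
\end{equation}

\subsection{The partition function}

For $\lambda > 0$, let $Z(\lambda) = \sum_G \lambda^{e(G)}$, where the sum is over all $F$-free $k$-graphs on $[n]$. Choose such a $G$ with probability $\lambda^{e(G)} / Z(\lambda)$ and let $\xi_e = \one[e \in G]$. This is an $F$-free array. Put $M = \binom{n}{k}$ and $\Lambda = \log(1+\lambda)$, and for $0 \le j \le n-k$ define
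\[
\psi_j = \frac{u_j + \Pr(e \in G) \log \lambda}{\Lambda} = \frac{\Ex[ h(q_j) + q_j \log \lambda ]}{\Lambda}, \qquad w_j = \frac{1}{M} \binom{n-j-1}{k-1}.
\]
The sequence $\psi_j$ is non-increasing, and $\psi_0 \le 1$ by~\eqref{eq:Gibbs}. The number $w_j$ is the proportion of $k$-sets whose smallest element is $j+1$, so $\sum_j w_j = 1$ and $w_j \le k/n$. Revealing the $k$-sets in order of their smallest elements shows that $H(G) \le M \sum_j w_j u_j$. Since $\log Z(\lambda) = H(G) + \Ex[e(G)] \log \lambda$, it follows that
\begin{equation}\label{eq:chain}
\log Z(\lambda) \le M \Lambda \sum_{j} w_j \psi_j.
\end{equation}

\begin{prop}\label{prop:Z}
Suppose that $3 \le s \le n$ and $(s/n)^{1/\kappa} \le \lambda \le s$. Then
\[
\sum_j w_j \max\{ \psi_j - \pi, 0 \} = O\big( \eta(s) \big),
\]
and consequently $\log Z(\lambda) \le \big( \pi + O(\eta(s)) \big) M \log(1+\lambda)$.
\end{prop}

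\begin{proof}
Let $K = 1 + (\log s) / \Lambda$. Since $\frac{1}{2} (s/n)^{1/\kappa} \le \Lambda \le 2 \log s$, we have
\[
K\Lambda \le 3 \log s \qquad \text{and} \qquad K^\kappa \le (6 \log s)^\kappa \cdot \frac{n}{s}.
\]
We claim that for every $q \in [0,1]$,
\begin{equation}\label{eq:pointwise}
\frac{h(q) + q \log \lambda}{\Lambda} \le \min\{ 1, Kq \} + \frac{1}{s}.
\end{equation}
The left-hand side is at most $1$, by~\eqref{eq:Gibbs}. On the other hand, applying~\eqref{eq:Gibbs} with $z = \lambda e^{-K\Lambda}$ gives
\[
h(q) + q \log \lambda - K \Lambda q \le \lambda e^{-K\Lambda} = \frac{\lambda}{(1+\lambda)s} \le \frac{\Lambda}{s},
\]
which proves~\eqref{eq:pointwise}.

Now substitute $q = q_j$ in~\eqref{eq:pointwise} and take expectations. Since $u_j - u_{j+L} = \Lambda( \psi_j - \psi_{j+L} )$, Theorem~\ref{thm:main} yields
\[
\psi_j \le d( L / K^\kappa ) + \frac{1}{s} + B ( \psi_j - \psi_{j+L} ), \qquad \text{where } B = 3 c_F \log s,
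\]
whenever $j + L \le n-k$. Let $t = \lceil B \log s \rceil$ and $R = 2tK^\kappa$. By Lemma~\ref{lemma:iterate},
\[
\psi_j \le d(j/R) + \frac{3}{s}
\]
for $t \le j \le n-k$. The same bound holds for $j < t$, because then $d(j/R) = 1$. Using $w_j \le k/n$ and~\eqref{eq:sum}, we conclude that
\[
\sum_j w_j \max\{ \psi_j - \pi, 0 \} \le 2k \, \delta(n/R) + \frac{3}{s}.
\]
As $R = O\big( (\log s)^{\kappa+2} \, n/s \big)$, the right-hand side is $O(\eta(s))$. The bound on $Z(\lambda)$ follows from~\eqref{eq:chain}.
\end{proof}

\subsection{Proofs of the counting theorems}

\begin{proof}[Proof of Theorems~\ref{thm:cliques} and~\ref{thm:count}]
Apply Proposition~\ref{prop:Z} with $\lambda = 1$ and $s = n$. Since $Z(1) = f_n(F)$ and $\pi M \le \ex(n,F)$, we obtain $\log_2 f_n(F) \le \ex(n,F) + O( \eta(n) n^k )$. The remaining assertions follow from~\eqref{eq:rates}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
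The lower bound is trivial. For the upper bound, we may assume that $m \le \ex(n,F)$ and, by increasing $C$, that $s$ is large. Let
\[
N = \ex(n,F) + \lceil C_0 \eta(s) M \rceil,
\]
where $C_0$ exceeds the implied constant in Proposition~\ref{prop:Z} and satisfies $C_0 \eta(s) \ge 1/s$. We may assume that $N < M$, since $f_{n,m}(F) \le \binom{M}{m}$. Then $\lambda = m / (N-m)$ satisfies $(s/n)^{1/\kappa} = p \le \lambda \le s$. By Proposition~\ref{prop:Z} and a standard estimate for binomial coefficients~\cite[Lemma~17.5.1]{CT},
\[
f_{n,m}(F) \le \frac{Z(\lambda)}{\lambda^m} \le \frac{(1+\lambda)^N}{\lambda^m} = e^{N h(m/N)} \le \sqrt{8m} \binom{N}{m}.
\]
It remains to absorb the factor $\sqrt{8m}$. Two edges of $F$ span at most $2k$ vertices, so $\kappa \ge 1/k$, and hence $m = pM \ge (s/n)^k (n/k)^k \ge (s/k)^2$. Therefore
\[
\binom{N + \lceil M/s \rceil}{m} \Big/ \binom{N}{m} \ge \left( 1 + \frac{1}{s} \right)^m \ge e^{\sqrt{m}/(2k)} \ge \sqrt{8m},
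\]
as $m$ is large. Since $N + \lceil M/s \rceil = \ex(n,F) + O( \eta(s) n^k )$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:extremal}]
A covering $k$-graph with at least two edges is not $k$-partite, so $\pi > 0$. The bound is therefore trivial if $t > \ex(n,F)/2$. Otherwise, $s = \Theta(n)$ for each $m$ with $\ex(n,F) - t \le m \le \ex(n,F)$, and Theorem~\ref{thm:sparse} gives $f_{n,m}(F) \le ( \ex(n,F) + E )^{E+t}$ with $E = O( n^{k-1} (\log n)^{\kappa+3} )$. Now sum over $m$.
\end{proof}

\subsection{Sharpness}

We finish with the example promised in Remark~\ref{rem:families}. Let $k \ge 3$. Call a pair of vertices in a $k$-graph \emph{heavy} if it is contained in a $(k-1)$-set that lies in at least two edges. Let $\F$ be the family of minimal $k$-graphs that have $k+1$ vertices any two of which form a heavy pair. This family is finite.

Let $G$ be an $\F$-free $k$-graph on $[n]$. An edge that contains a non-heavy pair has a $(k-1)$-subset that lies in no other edge, so there are at most $\binom{n}{k-1}$ such edges. The remaining edges are $k$-cliques in the $K_{k+1}$-free graph of heavy pairs, and by Zykov's theorem~\cite{Zy} there are at most $(n/k)^k$ of those.

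Conversely, take any subgraph of the balanced complete $k$-partite $k$-graph. Add to it a \emph{packing} inside one of the parts, that is, a family of $k$-sets no two of which share $k-1$ vertices. No pair inside a part is heavy, so the result is $\F$-free. If the part has $n'$ vertices, then we can choose $t = \big\lfloor \binom{n'}{k} / (2kn') \big\rfloor$ edges of a packing one at a time, with at least $\frac{1}{2} \binom{n'}{k}$ choices for each. This gives at least $(kn')^t$ packings. Therefore
\[
\ex(n,\F) = (n/k)^k + O(n^{k-1}) \quad \text{and} \quad \log_2 f_n(\F) \ge \ex(n,\F) + \Omega( n^{k-1} \log n ).
\]
The first estimate shows that $\pi = k!/k^k$ and $\delta(x) = O(\log x / x)$, as claimed.

\section{The typical structure of $F$-free hypergraphs}\label{sec:structure}

In this section, we prove Theorem~\ref{thm:structure}. Since the bound of Proposition~\ref{prop:Z} is nearly attained, all of the inequalities used in its proof must be nearly tight. We shall deduce that, once a constant proportion of the links have been revealed, the likely edges among the other vertices form an almost $F$-free hypergraph of almost extremal density. We then glue several such hypergraphs together.

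\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $n$ be large and let $G$ be a uniformly random $F$-free $k$-graph on $[n]$. We use the notation of Section~\ref{sec:count} with $\lambda = 1$ and $s = n$, so that $\psi_j = u_j / \log 2$ and $K = 1 + \log_2 n$. Write $\eta = \eta(n)$, $h_2 = h / \log 2$, and $v = v(F)$.

By~\eqref{eq:chain}, we have $\sum_i w_i \psi_i \ge \ex(n,F) / M \ge \pi$. Together with Proposition~\ref{prop:Z}, this gives $\sum_i w_i | \psi_i - \pi | = O(\eta)$. Fix $j = \lfloor n / (4v+4) \rfloor$. The sequence $\psi_i$ is non-increasing, and both $\sum_{i \le j} w_i$ and $\sum_{i \ge 2j} w_i$ are bounded away from zero. Hence
\begin{equation}\label{eq:flat}
\Ex\big[ h_2(q_j) \big] = \psi_j = \pi + O(\eta) \qquad \text{and} \qquad u_j - u_{2j} = O(\eta).
\end{equation}

\begin{claim*}
We have $\Pr( e \in G, \ q_j < 1/4 ) = O(K\eta)$ and $\Pr( q_j \ge 1/4 ) \ge \pi - O(K\eta)$.
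\end{claim*}

\begin{proof}[Proof of claim]
Let $g(q) = \min\{ 1, 2Kq \} + 1/n - h_2(q)$, which is non-negative by~\eqref{eq:pointwise}. Apply Theorem~\ref{thm:main} with $L = j$ and with $2K$ in place of $K$. Since $d( j / (2K)^\kappa ) = \pi + O(\eta)$, it follows from~\eqref{eq:flat} that $\Ex[ g(q_j) ] = O(K\eta)$.

Let $q < 1/4$. If $2Kq \le 1$, then~\eqref{eq:pointwise} gives $g(q) \ge Kq \ge h_2(q) - 1/n$. Otherwise, $g(q) \ge 1 - h_2(1/4) > 1/6$. In both cases $q + h_2(q) \le 12 g(q) + 1/n$, and so
\[
\Ex\big[ \big( q_j + h_2(q_j) \big) \one[ q_j < 1/4 ] \big] = O(K\eta).
\]
This proves the first assertion. The second follows from~\eqref{eq:flat}, because $h_2 \le 1$.
\end{proof}

Fix disjoint sets $U_1, \ldots, U_{v+1} \subseteq [n]$, each of size $j$. For each $i$, let
\[
T_i = \left\{ e \in \binom{[n] \setminus U_i}{k} \colon \Pr\big( e \in G \mid \xi^{U_i} \big) \ge \frac{1}{4} \right\}.
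\]
Let $T^*$ consist of the $k$-sets $e$ that belong to $T_i$ for every $i$ with $e \cap U_i = \emptyset$. By the claim,
\begin{equation}\label{eq:outside}
\Ex\big[ | G \setminus T^* | \big] = O( K \eta n^k ).
\end{equation}

We next show that $T^*$ is large. Suppose that $e$ is disjoint from two distinct sets $U_i$ and $U_{i'}$. Let $q = \Pr( e \in G \mid \xi^{U_i} )$ and $q' = \Pr( e \in G \mid \xi^{U_i \cup U_{i'}} )$. By Pinsker's inequality, $\Ex[ (q - q')^2 ] \le ( u_j - u_{2j} ) / 2$. The event $e \in T_i \setminus T_{i'}$ is determined by $\xi^{U_i \cup U_{i'}}$, and on this event either $q' \ge 1/8$ or $|q - q'| \ge 1/8$. Therefore, by the claim and~\eqref{eq:flat},
\[
\Pr( e \in T_i \setminus T_{i'} ) \le 8 \Pr( e \in G \setminus T_{i'} ) + 64 \, \Ex\big[ (q - q')^2 \big] = O(K\eta).
\]
Every $k$-set $e$ is disjoint from some $U_i$, and then $\Pr( e \in T_i ) \ge \pi - O(K\eta)$. Since $\ex(n,F) \le (\pi + \eta) M$, we obtain
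\begin{equation}\label{eq:large}
\Ex\big[ e(T^*) \big] \ge \ex(n,F) - O( K \eta n^k ).
\end{equation}

Finally, we destroy the copies of $F$. Write $\nu(\cdot)$ for the largest number of edge-disjoint copies of $F$ in a hypergraph. Let $Y \subseteq [n] \setminus U_i$ have size $j + k$, and let $q$ now be the vector of Lemma~\ref{lemma:pinning} with $U = U_i$. Each copy of $F$ in $T_i[Y]$ appears in $X_q$ with probability at least $4^{-r}$, so $\Phi(q) \ge 4^{-r} \nu( T_i[Y] )$. By Lemma~\ref{lemma:pinning} and~\eqref{eq:flat}, it follows that $\Ex[ \nu( T_i[Y] ) ] = O( \eta n^k )$. A uniformly random such $Y$ contains any given $v$ vertices of $[n] \setminus U_i$ with probability bounded away from zero, and hence $\Ex[ \nu(T_i) ] = O( \eta n^k )$.

Let $D_i$ be the union of a maximal family of edge-disjoint copies of $F$ in $T_i$, and let $T = T^* \setminus \bigcup_i D_i$. A copy of $F$ in $T$ would avoid some $U_i$ and would thus lie in $T_i \setminus D_i$, which is impossible. So $T$ is $F$-free. By~\eqref{eq:outside} and~\eqref{eq:large}, the non-negative random variables $|G \setminus T|$ and $\ex(n,F) - e(T)$ both have expectation $O( \eta n^k \log n )$. The theorem follows from Markov's inequality.
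\end{proof}

\section{Tur\'an's problem in random hypergraphs}\label{sec:random}

In this section, we prove Theorem~\ref{thm:random}. There is one new difficulty. The links of an optimal $F$-free subgraph depend on the whole random hypergraph, so revealing them biases the edges that have not yet been examined. We bound this bias by the entropy of the links given the random edges that they touch. That entropy is in turn controlled by the recursion of Lemma~\ref{lemma:iterate}.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
By increasing $C$, we may assume that $s$ (and hence $n$) is large and that $\tau \le s/4$. Let $X = G^k(n,p)$, and let $G$ be chosen uniformly at random among the largest $F$-free subgraphs of $X$. Writing $X_e$ and $G_e$ for the indicators of $e \in X$ and $e \in G$, we obtain an $F$-free array $\xi_e = (X_e, G_e)$. Define $\sigma$ by $\Pr( e \in G ) = (\pi + \sigma) p$. Intersecting $X$ with a fixed extremal $k$-graph shows that $\sigma \ge 0$, and our task is to bound $\sigma$ from above. Let
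\[
a_j = \frac{1}{p} \, I\big( X_e ; \xi^{[j]} \big) \qquad \text{and} \qquad b_j = \frac{1}{p} \, H\big( G_e \mid X_e, \xi^{[j]} \big),
\]
so that $u_j = h(p) - p a_j + p b_j$. The sequence $a_j$ is non-decreasing. The sequence $b_j$ is non-increasing, and $b_0 \le 1$ because $G \subseteq X$. Let $J = \lceil \tau n / s \rceil \le n/2$ and $A = \log s$.

\medskip
\noindent
\textbf{Step 1: The bias.} Let $X'$ be the part of $X$ that is disjoint from $[J]$, and let $X''$ and $G''$ be the parts of $X$ and $G$ that meet $[J]$. The coordinates of $X'$ are independent of each other and of $X''$. Hence
\begin{align*}
\binom{n-J}{k} p a_J & \le I( X' ; X'', G'' ) = I( X' ; G'' \mid X'' ) \\
& \le H( G'' \mid X'' ) \le \sum_{j=0}^{J-1} \binom{n-j-1}{k-1} p b_j,
\end{align*}
where in the last step we reveal the edges of $G''$ in order of their smallest elements. Thus
\begin{equation}\label{eq:bias}
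a_J = O\bigg( \frac{1}{n} \sum_{j=0}^{J-1} b_j \bigg),
\end{equation}
and in particular $a_J = O(1)$.

\medskip
\noindent
\textbf{Step 2: The recursion.} Applying~\eqref{eq:Gibbs} with $z = s$ and with $z = 1/s$ shows that
\[
y + \frac{h(y)}{A} \le \min\{ 1, 2y \} + \frac{1}{s} \qquad \text{for all $y \in [0,1]$.}
\]
Let $p_j = \Pr( e \in X \mid \xi^{[j]} ) \ge q_j$. We substitute $y = q_j / p_j$ (or $y = 0$ if $p_j = 0$) and multiply by $p_j$. With $K = 2/p$, this gives
\begin{equation}\label{eq:pointwise2}
q_j + \frac{p_j h(y)}{A} \le p \min\{ 1, K q_j \} + | p_j - p | + \frac{p_j}{s}.
\end{equation}
Here $\Ex[ q_j ] = (\pi + \sigma) p$, $\Ex[ p_j h(y) ] = p b_j$, and $\Ex[ p_j ] = p$. Relative entropy dominates the squared Hellinger distance, so $\Ex[ ( \sqrt{p_j} - \sqrt{p} )^2 ] \le p a_j$. Since $\Ex[ ( \sqrt{p_j} + \sqrt{p} )^2 ] \le 4p$, the Cauchy--Schwarz inequality gives $\Ex[ |p_j - p| ] \le 2p \sqrt{a_j}$. Now set
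\[
x_j = \sigma + \frac{b_j}{A} \qquad \text{and} \qquad \theta = 2 c_F a_J + 2 \sqrt{a_J} + \frac{1}{s}.
\]
If $j + L \le J$, then $K( u_j - u_{j+L} ) \le 2A ( x_j - x_{j+L} ) + 2 a_J$. Taking expectations in~\eqref{eq:pointwise2}, dividing by $p$, and applying Theorem~\ref{thm:main}, we obtain
\[
x_j \le d( L / K^\kappa ) - \pi + \theta + B ( x_j - x_{j+L} ), \qquad \text{where } B = 2 c_F A.
\]
The sequence $x_j$ is non-increasing and $x_0 \le 2$. Let $t = \lceil B \log s \rceil$ and $R = 2t K^\kappa$. Lemma~\ref{lemma:iterate} yields
\begin{equation}\label{eq:xj}
x_j = O\big( d(j/R) - \pi + \theta \big)
\end{equation}
for $t \le j \le J$. This bound also holds for $j < t$, since then $d(j/R) - \pi = 1 - \pi > 0$.

\medskip
\noindent
\textbf{Step 3: Combining the two bounds.} Let $D = \delta(J/R)$ and $\beta = AJ/n \ge 1/s$. As $\sigma \ge 0$, we have $b_j \le A x_j$. Hence~\eqref{eq:bias}, \eqref{eq:xj}, and~\eqref{eq:sum} give $a_J = O( \beta (D + \theta) )$. Recalling that $a_J = O(1)$, we deduce that
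\[
\theta \le O\big( \sqrt{a_J} \big) + \frac{1}{s} \le O\big( \sqrt{ \beta (D + \theta) } \big) + \beta \le \frac{D + \theta}{2} + O(\beta).
\]
Therefore $\theta = O(D + \beta)$, and by~\eqref{eq:xj},
\[
\sigma \le x_J = O( D + \beta ).
\]
Since $R = O( (\log s)^2 \, n/s )$ and $\tau n/s \le J \le 2 \tau n/s$, we have $D = O( (\log s)^2 \delta(\tau) )$ and $\beta = O( \tau (\log s) / s )$. This proves the first assertion. The second follows by taking $\tau = \sqrt{s}$ and using~\eqref{eq:rates} and $\sigma \ge 0$.
\end{proof}

\end{document}
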